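\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bfG{{\mathbf G}}
\newcommand\bfH{{\mathbf H}}
\newcommand\bfL{{\mathbf L}}
\newcommand\sfk{{\mathsf k}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fo{{\mathfrak o}}
\newcommand\OO{{\mathbb O}}
\newcommand\CC{{\mathbb C}}
\newcommand\Fq{{\mathbb F_q}}
\newcommand\cB{{\mathcal B}}
\newcommand\cF{{\mathcal F}}
\newcommand\bc{{\mathbf c}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Frob{\mathrm{Frob}}
\newcommand\WF{\mathrm{WF}}
\newcommand\sgn{\mathrm{sgn}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Irr{Irr}
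\DeclareMathOperator\Coh{Coh}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\tr{tr}

\title{Rational Wavefront Sets and a Reciprocity Law\\ for Fourier Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bfG$ be a split adjoint simple group. A rational point $e$ of a special nilpotent orbit determines a Galois representation $r_e$ with values in Lusztig's canonical quotient. Over a $p$-adic field with $p$ large, consider an Iwahori-spherical representation whose Aubert--Zelevinsky dual has special monodromy (three orbits in types $E_7$ and $E_8$ are excluded). We prove that if a rational point $e$ of the dual orbit occurs in the local character expansion, then $r_e$ is the image of the Langlands parameter in the canonical quotient. Over a number field, it follows that a nonzero Fourier coefficient along the orbit dual to the Arthur $SL(2)$ produces a Galois representation which matches the Satake parameters. For $F_4$ and $E_8$ this attaches quartic and quintic \'etale algebras to automorphic representations.
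\end{abstract}

\tableofcontents

\section{Introduction}

Let $\bfG$ be a split adjoint simple group over a $p$-adic field $\sfk$ with residue field $\Fq$, and let $X$ be an irreducible smooth representation of $\bfG(\sfk)$. Near the identity, the character of $X$ is given by the Howe--Harish-Chandra expansion
\begin{equation}\label{eq:lce}
\Theta_X\circ\exp=\sum_e c_e(X)\,\hat\mu_e ,
\end{equation}
where $e$ runs over the nilpotent $\bfG(\sfk)$-orbits in $\fg(\sfk)$. The maximal orbits with $c_e(X)\ne0$ form the \emph{wavefront set} $\WF(X)$.

Ciubotaru, Mason-Brown and Okada \cite{CMO} ask how (\ref{eq:lce}) reflects the Langlands parameter. For a unipotent supercuspidal representation with parameter $(\tau,n,\rho)$, they show that $\WF(X)$ becomes over $\bar\sfk$ the Spaltenstein dual $d(\OO^\vee)$ of the orbit $\OO^\vee$ of $n$. They also compute Okada's refinement \cite{Oka} over the maximal unramified extension. For other representations one uses the parameter of the Aubert--Zelevinsky dual; see \cite{Wal,CMO1,CMO2}, and \cite{Jia,CK,HLLS,AC} for the upper bound $d(\OO^\vee)$ in general. These formulas involve only $n$, and the invariants which they compute forget the $\sfk$-structure of the orbits.

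In this article we show that the $\sfk$-structure records the semisimple part of the parameter. Let $\OO$ be a special nilpotent orbit, with canonical quotient $\bar A=\bar A(\OO)$. If $e\in\OO$ is rational over a field, the Galois group of that field permutes the irreducible components of the Springer fibre of $e$. This defines a homomorphism (Section \ref{s:galois})
\[
r_e:\Gal\longrightarrow \bar A .
\]
On the dual side, let $n\in\OO^\vee=d(\OO)$ and write $\tau=s\,q^{h/2}$, where $s$ centralizes an $\mathfrak{sl}_2$-triple $(n,h,n^-)$. Then $s$ has an image $\bar s$ in $\bar A(\OO^\vee)\cong\bar A$. Assume that $p$ is large, and that $\OO$ is not one of the three orbits attached to Lusztig's exceptional families. Let $X$ be the Aubert--Zelevinsky dual of the Iwahori-spherical representation with parameter $(\tau,n,\rho)$. We prove in Theorem \ref{thm:local} that, for every $e\in\OO(\sfk)$,
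\begin{equation}\label{eq:main}
c_e(X)\neq0\quad\Longrightarrow\quad r_e\text{ is unramified and } r_e(\Frob)\text{ is conjugate to }\bar s .
\end{equation}
Moreover $c_e(X)\ne0$ for some $e$ and $\rho$. There is no hypothesis on the infinitesimal character.

The homomorphism $r_e$ also makes sense over a number field $K$, and (\ref{eq:main}) then becomes a reciprocity law. Let $\Pi$ be an automorphic representation of $\bfG(\mathbb A_K)$ whose Satake parameters have the shape $s_v\,q_v^{h/2}$ at almost all places. Arthur's conjectures suggest that the classes $\bar s_v$ are the Frobenius classes of a Galois representation. Theorem \ref{thm:global} constructs this representation from a Fourier coefficient: if $\Pi$ has a nonzero coefficient along $e\in\OO(K)$, then $\bar s_v$ is conjugate to $r_e(\Frob_v)$ for almost all $v$.

The result is most complete for the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$. Their rational forms are the \'etale algebras of degree $3$, $4$ and $5$ \cite{WY}, and $\bar s=s$. Thus an automorphic representation of $E_8$ of type $E_8(a_7)$ has Fourier coefficients for at most one quintic algebra. If it has one, then that algebra determines almost all of its Satake parameters (Corollary \ref{cor:global}).

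The closest earlier results come from theta correspondences. For classical groups, the role of discriminants is visible in the theory of singular automorphic forms \cite{Li}. For $G_2$, the link between cubic algebras and Arthur parameters is due to Huang, Magaard and Savin \cite{HMS} and to Gan, Gurevich and Jiang \cite{GGJ}; see also \cite{Seg}. Rational wavefront sets of classical groups are studied from another point of view in \cite{JLLMZ}. Over finite fields, the role of the canonical quotient goes back to Kawanaka \cite{Kaw} and Lusztig \cite{Lus92}; see \cite{BDT,Wan} for recent results. Reeder \cite{Ree} computed the types of the unipotent discrete series of exceptional groups at a hyperspecial vertex.

Our proof uses no theta correspondence. The test functions of Barbasch and Moy \cite{BM97} reduce (\ref{eq:main}) to a question about the restriction of $X$ to an arbitrary parahoric subgroup. We answer it by comparing the tensor category of a cell in a finite Weyl group with that of a cell in the affine Weyl group, a comparison first made in \cite{BFO}. The outcome is a finite set on which both the parameter and the Frobenius of $e$ act, and on which they must have a joint fixed point. The number of fixed points can be computed at $s=1$, by the ordinary Springer correspondence.

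We do not treat nonspecial monodromy, or unipotent representations without Iwahori-fixed vectors. Nor do we separate rational orbits with the same $r_e$.

\section{Preliminaries}

Let $\fo$ be the ring of integers of $\sfk$ and $\varpi$ a uniformizer. We assume that $p$ is larger than a constant depending only on the root datum of $\bfG$. We regard $\bfG$ as a Chevalley group, with split maximal torus $\mathbf T$, Weyl group $W$ and complex dual group $G^\vee$. Nilpotent orbits, their component groups and Springer representations are identified over $\CC$, $\bar\sfk$ and $\overline{\mathbb F}_q$. We write $F$ for the Frobenius of $\Fq$ and $\sim$ for conjugacy.

\subsection{Nilpotent orbits and families}\label{s:families}

Let $\bfH$ be a split connected reductive group. For a nilpotent $e\in\fh$, let $\cB_e$ be the Springer fibre, and put $H^*(\cB_e)=\bigoplus_iH^{2i}(\cB_e)(i)$. The Weyl group acts on this space, trivially on $H^0$. If $e\in\OO$ we put $b(\OO)=\dim\cB_e$.

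A special orbit $\OO$ determines a family $\cF_\OO$ of Weyl group representations, on which Lusztig's $a$-function equals $b(\OO)$. It also determines a quotient $a\mapsto\bar a$ of the component group $A(\OO)$. This quotient $\bar A(\OO)$ is a product of symmetric groups $S_m$ with $m\le5$. Lusztig labels the members of $\cF_\OO$ as $E_{(y,\sigma)}$, where $y\in\bar A(\OO)$ is taken up to conjugacy and $\sigma\in\Irr Z_{\bar A(\OO)}(y)$. We call a pair $(y,\sigma)$ \emph{principal} if it occurs as a label. The pairs $(y,1)$ are principal, and $\sigma$ is self-dual in every principal pair.

We call a special orbit \emph{ordinary} if none of its simple factors is $A_4+A_1$ in $E_7$, or $A_4+A_1$ or $E_6(a_1)+A_1$ in $E_8$. We use the following facts.

\begin{enumerate}
\item[(F1)] \cite[Chapter 13]{Lus84}, \cite{Lus14}, \cite[Proposition 2.2]{GM}. Let $e\in\OO$, with $\OO$ special. The members of $\cF_\OO$ which occur in $H^*(\cB_e)$ are the $E_{(1,\sigma)}$. They occur only in the top degree, with multiplicity space $\sigma$. Every other constituent lies in a family $\cF_{\OO'}$ with $\OO'>\OO$. If $\bfH$ is simple, then $(1,\sigma)$ is principal unless $\sigma=\sgn$ and $\OO$ is one of
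\begin{equation}\label{eq:three}
G_2(a_1),\qquad F_4(a_3),\qquad E_8(a_7).
\end{equation}
For these three orbits the centralizer of an $\mathfrak{sl}_2$-triple is $\bar A(\OO)=S_3,S_4,S_5$ respectively.

\item[(F2)] \cite[Chapters 4 and 13]{Lus84}, \cite[Section 4]{BV}. We have $\cF_\OO\otimes\sgn=\cF_{d(\OO)}$. If $\OO$ is ordinary, there is an isomorphism $\bar A(\OO)\cong\bar A(d(\OO))$ under which tensoring with $\sgn$ preserves labels. We use it to identify the two groups, and put $E^\vee_{(y,\sigma)}=E_{(y,\sigma)}\otimes\sgn$.

\item[(F3)] \cite{Som,Ach}. Let $x\in\bfG$ be semisimple. Let $\OO_x$ be a special orbit of $Z_\bfG(x)^\circ$, and let $\OO'$ be the $\bfG$-orbit containing it. Truncated induction takes the special member of $\cF_{\OO_x}\otimes\sgn$ to the Springer representation of an orbit $d_S(\OO',x)\subset\fg^\vee$. In particular $b(d_S(\OO',x))=a(\cF_{\OO_x}\otimes\sgn)$. We have $d_S(\OO',x)\le d(\OO')$. If $\OO'$ is special, equality holds exactly when $\bar x=1$ in $\bar A(\OO')$.
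\end{enumerate}

\subsection{The Galois representation of a nilpotent element}\label{s:galois}

A nilpotent $e\in\fh(\Fq)$ is \emph{split} if $F$ fixes every component of $\cB_e$. By \cite{Sho83,BS} (see \cite[Section 5]{Sho87}), every orbit of a simple group contains a split element, with one exception. The exception is $E_8(b_6)$, for which $A=S_3$ and $\bar A=S_2$. If $e_1$ is a point of this orbit for which $F$ acts trivially on $A(e_1)$, then
\begin{equation}\label{eq:b6}
F\text{ acts on the $\sgn$-isotypic part of }H^{\mathrm{top}}(\cB_{e_1})\text{ by }\Big(\frac q3\Big),
\end{equation}
and it acts trivially on the other isotypic parts. If $\bfH$ has no factor $E_8$ and $e$ is split, then $F$ acts trivially on all of $H^*(\cB_e)$.

\begin{lemma}\label{lem:levi}
Let $\bfL$ be a split Levi subgroup of $\bfH$ with no factor $E_8$. A split element $e$ of $\mathfrak l(\Fq)$ is split in $\fh(\Fq)$.
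\end{lemma}
\begin{proof}
The fixed locus of $Z(\bfL)^\circ$ on $\cB_e$ is a disjoint union of copies, defined over $\Fq$, of the Springer fibre of $e$ in $\bfL$. The odd cohomology of $\cB_e$ vanishes. Hence, by localization in equivariant cohomology, $F$ has the same eigenvalues on the twisted cohomology of $\cB_e$ as on that of the fixed locus. They all equal $1$, so $F$ permutes the components trivially.
\end{proof}

Let $L$ be either $\Fq$ or a field of characteristic $0$. Let $\OO$ be special and $e\in\OO(L)$. The group $\Gal(\bar L/L)$ acts on $H^{\mathrm{top}}(\cB_e)$ and commutes with the Weyl group. It therefore preserves
\[
H_e=\bigoplus_{(1,\sigma)\text{ principal}}\sigma\otimes E_{(1,\sigma)}\ \subset\ H^{\mathrm{top}}(\cB_e),
\]
a space on which $\bar A(\OO)$ acts faithfully.

\begin{lemma}\label{lem:re}
The Galois action on $H_e$ is given by a continuous homomorphism $r_e:\Gal(\bar L/L)\to\bar A(\OO)$.
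\end{lemma}
\begin{proof}
Twisting $e$ by a cocycle $z$ in its centralizer multiplies the action of $\gamma\in\Gal(\bar L/L)$ by $\bar z_\gamma$. So it suffices to treat one point of $\OO(L)$. Over $\Fq$, use a split element or (\ref{eq:b6}). In characteristic $0$, take a point of $\OO(\mathbb Q)$. Almost all Frobenius elements act through $\bar A(\OO)$, and Chebotarev's theorem concludes the proof.
\end{proof}

Up to conjugacy, $r_e$ depends only on the $\bfH(L)$-orbit of the line through $e$. Over $\Fq$ we fix a base point of $\OO(\Fq)$ with $r(F)=1$, and write $\bar e_a$ for its twist by $a\in A(\OO)$. Then $r_{\bar e_a}(F)=\bar a$.

For the orbits (\ref{eq:three}), the centralizer of $e$ is an extension of $S_m$ by a unipotent group. Hence $r_e$ determines the $\bfG(L)$-orbit of $e$. This is the parametrization by \'etale algebras of degree $m$ in \cite{WY}.

\subsection{The Bruhat--Tits building}

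Let $J$ be a proper subset of the affine simple roots. It defines a facet, a parahoric subgroup with pro-unipotent radical $U_J$, and a finite Weyl group $W_J$. We embed $W_J$ in $W$ by taking linear parts. Choose a point $\lambda/m$ of the facet, with $\lambda\in X_*(\mathbf T)$ and $p\nmid m$. Put $x_J=\lambda(\zeta)$, where $\zeta$ is a primitive $m$-th root of unity. The reductive quotient of the parahoric subgroup is then the split group $\bfG_J=Z_\bfG(x_J)^\circ$. We write $J_0$ for the set of finite simple roots, so that $\bfG_{J_0}=\bfG$.

Lifting $\mathfrak{sl}_2$-triples attaches a nilpotent orbit in $\fg(\sfk)$ to each nilpotent $\bar e\in\fg_J(\Fq)$. Every orbit is the lift of a pair $(J,\bar e)$ with $\bar e$ \emph{distinguished} \cite{DeB2}. This means that $\bar e$ does not lie in the Lie algebra of an $\Fq$-Levi factor of a proper $\Fq$-parabolic subgroup of $\bfG_J$. We write $e_a$ for a lift of $(J_0,\bar e_a)$.

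For $\bar e\in\fg_J(\Fq)$, the symbol $r_{\bar e}$ refers to the group $\bfG$, and $r^J_{\bar e}$ refers to $\bfG_J$.

\begin{lemma}\label{lem:lift}
Let $e$ be a lift of $(J,\bar e)$. Suppose that $\bar e$ lies in a special $\bfG$-orbit $\OO$, and that $\bar x_J=1$ in $\bar A(\OO)$. Then $r_e$ is unramified and $r_e(\Frob)\sim r_{\bar e}(F)$.
\end{lemma}
\begin{proof}
Lift an $\mathfrak{sl}_2$-triple through $\bar e$ to $\fg_J(\fo)$, and let $e^0$ be the resulting lift of $\bar e$. We may take $e=\Ad(\lambda(\varpi^{-1/m}))e^0$. As $e^0$ is an $\fo$-point of the orbit $\OO$, the homomorphism $r_{e^0}$ is unramified, with Frobenius $r_{\bar e}(F)$. Now $e$ is the twist of $e^0$ by a cocycle with values in $\lambda(\mu_m)=\langle x_J\rangle$. This group has trivial image in $\bar A(\OO)$.
\end{proof}

\subsection{Wavefront sets}

We define Fourier transforms by the Killing form $\kappa$ and a character $\psi$ which is trivial on $\varpi\fo$ but not on $\fo$. Another choice of $\psi$ rescales the elements $e$ in (\ref{eq:lce}), and so does not affect $r_e$. The measures $\mu_e$ are normalized as in \cite{MW}. Let $\gamma_{\bar e}$ be the generalized Gelfand--Graev character of $\bfG_J(\Fq)$ attached to $\bar e$ \cite{Kaw}.

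\begin{lemma}\label{lem:bm}
Let $X$ have depth $0$, and let $e$ be a lift of $(J,\bar e)$. Suppose that $c_{e'}(X)=0$ whenever the geometric orbit of $e'$ is strictly larger than that of $e$. Then $\langle\gamma_{\bar e},X^{U_J}\rangle$ is a nonzero multiple of $c_e(X)$. If $J=J_0$, the two numbers are equal.
\end{lemma}
\begin{proof}
The first assertion follows from \cite{BM97} and \cite{DeB1}; see also \cite{Oka}.

Let $J=J_0$, and let $\OO$ be the geometric orbit of $e$. The character $\gamma_{\bar e}$ is induced from a linear character of a unipotent subgroup $\mathbf N(\Fq)$, where $\dim\mathbf N=\frac12\dim\OO$. The Fourier transform of the corresponding idempotent is the characteristic function of the preimage $C$ of $\bar e+\mathfrak n^\perp$ in $\fg(\fo)$. So the multiple is $\mu_e(C)$.

The space $\bar e+\mathfrak n^\perp$ is the product of $\mathbf N$ and a Slodowy slice \cite{GG}. It therefore meets the closure of $\OO$ in the single free orbit $\mathbf N\bar e$. Hence $C$ meets the orbit of $e$ in $q^{\dim\OO/2}$ residue discs. Each has symplectic volume $q^{-\dim\OO/2}$, so $\mu_e(C)=1$.
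\end{proof}

\subsection{Langlands classification of Iwahori-spherical representations}

Let $(n,h,n^-)$ be an $\mathfrak{sl}_2$-triple in $\fg^\vee$, with centralizer $R^\vee\subset G^\vee$. Let $s\in R^\vee$ be semisimple, and let $\rho$ be an irreducible representation of $\pi_0(Z_{R^\vee}(s))$ which occurs in $H^*(\cB_n^s)$. Kazhdan and Lusztig \cite{KL} attach an irreducible Iwahori-spherical representation to $(s\,q^{h/2},n,\rho)$, and all such representations arise in this way. We write
\[
X(s,n,\rho)
\]
for its \emph{Aubert--Zelevinsky dual}. The unramified representation with Satake parameter $\tau$ is $X(s,n,1)$, where $n$ lies in the dense $Z_{G^\vee}(\tau)$-orbit of the $q$-eigenspace of $\Ad(\tau)$ and $\tau=s\,q^{h/2}$.

\section{Main results}

\begin{prop}\label{prop:main}
Let $\OO\subset\fg$ be a special orbit and let $X=X(s,n,\rho)$. Let $\bar e\in\fg_J(\Fq)$ be a nilpotent element whose $\bfG$-orbit is $\ge\OO$, and suppose that $\langle\gamma_{\bar e},X^{U_J}\rangle\ne0$.
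\begin{enumerate}
\item[(a)] We have $\dim\cB_n\ge b(d(\OO))$. If $n\in d(\OO)$, then $\bar e\in\OO$ and $\bar x_J=1$.
\item[(b)] If $n\in d(\OO)$, the orbit $\OO$ is ordinary and $\bar e$ is distinguished, then $r_{\bar e}(F)\sim\bar s$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:mean}
Let $\OO$ be ordinary, let $n\in d(\OO)$, and let $s\in R^\vee$ be semisimple. There is a character $\alpha_s$ of $Z_{R^\vee}(s)$, occurring in $H^*(\cB_n^s)$, with the following property. For every $\rho$, the mean of $\langle\gamma_{\bar e_a},X(s,n,\rho)^{U_{J_0}}\rangle$ over the elements $a\in A(\OO)$ with $\bar a=\bar s$ is
\begin{equation}\label{eq:mean}
\sum_{\sigma:\ (\bar s,\sigma)\text{ principal}}\dim\sigma\cdot\dim\Hom_{Z_{R^\vee}(s)}(\rho,\sigma\otimes\alpha_s).
\end{equation}
\end{prop}

Both propositions are proved in Section \ref{s:proof}.

\begin{theorem}\label{thm:local}
Let $\OO\subset\fg$ be an ordinary special orbit, let $n\in d(\OO)$, and let $X=X(s,n,\rho)$.
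\begin{enumerate}
\item[(i)] Let $e\in\OO(\sfk)$ satisfy $c_e(X)\ne0$. Then the orbit of $e$ belongs to $\WF(X)$, the homomorphism $r_e$ is unramified, and
\[
r_e(\Frob)\sim\bar s .
\]
\item[(ii)] The mean of $c_{e_a}(X)$ over the $a\in A(\OO)$ with $\bar a=\bar s$ is given by (\ref{eq:mean}). In particular, it is positive for $\rho=\alpha_s$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that some $e'$ with $c_{e'}(X)\ne0$ has geometric orbit $\OO'>\OO$, and choose $\OO'$ maximal. Write $e'$ as a lift of a pair $(J,\bar e)$. By Lemma \ref{lem:bm}, Proposition \ref{prop:main}(a) applies, and it gives $\OO'=\OO$. This is a contradiction.

Consequently each $e\in\OO(\sfk)$ with $c_e(X)\neq0$ belongs to $\WF(X)$, and Lemma \ref{lem:bm} applies to all points of $\OO(\sfk)$. Write such an $e$ as a lift of a distinguished pair $(J,\bar e)$. Proposition \ref{prop:main} gives $\bar x_J=1$ and $r_{\bar e}(F)\sim\bar s$, so (i) follows from Lemma \ref{lem:lift}. Part (ii) follows from Lemma \ref{lem:bm} and Proposition \ref{prop:mean}.
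\end{proof}

\begin{cor}\label{cor:local}
Let $\OO$ be one of the orbits (\ref{eq:three}) and let $n\in d(\OO)$, so that $s\in R^\vee=S_m$. Exactly one $\bfG(\sfk)$-orbit in $\OO(\sfk)$ occurs in the expansion of $X(s,n,\rho)$. It corresponds to the unramified \'etale algebra of degree $m$ with Frobenius $s$, and its coefficient is $\dim\rho$.
\end{cor}
\begin{proof}
Here $A(\OO)=\bar A(\OO)$, and $r_e$ determines the orbit of $e$. By Theorem \ref{thm:local}, no other orbit occurs. The coefficient is $\dim\rho$ whenever $\rho=\sigma\otimes\alpha_s$ with $(s,\sigma)$ principal, and each such $\rho$ occurs in $H^*(\cB_n^s)$ by Proposition \ref{prop:hyper} below. This accounts for $|\cF_\OO|=4$, $11$, $17$ pairs $(s,\rho)$. By the Springer correspondence for the groups $Z_{G^\vee}(s)$, the total number of pairs is
\[
2+1+1,\qquad 4+2+3+1+1,\qquad 6+3+3+2+1+1+1
\]
respectively (compare \cite{Ree}). So there are no other pairs.
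\end{proof}

Now let $K$ be a number field, with ad\`ele ring $\mathbb A$, and let $\psi$ be a nontrivial character of $\mathbb A/K$. Complete $e\in\OO(K)$ to an $\mathfrak{sl}_2$-triple over $K$. Let $\mathbf N_e$ be the unipotent subgroup whose Lie algebra is the sum of the weight spaces of weight $\le-2$. The \emph{Fourier coefficient along $e$} is the functional
\[
\varphi\longmapsto\int_{\mathbf N_e(K)\backslash\mathbf N_e(\mathbb A)}\varphi(u)\,\psi(-\kappa(e,\log u))\,du
\]
on the space of automorphic forms.

\begin{theorem}\label{thm:global}
Let $\OO\subset\fg$ be an ordinary special orbit and let $n\in d(\OO)$. Let $\Pi$ be an irreducible subrepresentation of the space of automorphic forms on $\bfG(\mathbb A)$. Suppose that, for almost all places $v$, the Satake parameter of $\Pi_v$ is conjugate to $s_v\,q_v^{h/2}$ with $s_v\in R^\vee$. If the Fourier coefficient along $e\in\OO(K)$ is nonzero on $\Pi$, then the Galois representation $r_e:\Gal(\bar K/K)\to\bar A(\OO)$ satisfies
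\[
r_e(\Frob_v)\sim\bar s_v\qquad\text{for almost all }v .
\]
In particular, up to conjugacy, $r_e$ is the same for all such $e$.
\end{theorem}
\begin{proof}
Let $v$ be a place as in the hypothesis, of large residue characteristic, and put $\tau=s_vq_v^{h/2}$. The Fourier coefficient gives a nonzero degenerate Whittaker functional on $\Pi_v$. By \cite{MW}, there is an $e'$ with $c_{e'}(\Pi_v)\ne0$ whose $\bfG(K_v)$-orbit has $e$ in its closure.

Let $n'$ lie in the dense $Z_{G^\vee}(\tau)$-orbit of the $q_v$-eigenspace of $\Ad(\tau)$, so that $n'$ is the nilpotent parameter of $\Pi_v$ in our notation. Apply Lemma \ref{lem:bm} and Proposition \ref{prop:main}(a) to a maximal geometric orbit $\ge\OO$ in the expansion of $\Pi_v$. We obtain $\dim\cB_{n'}\ge\dim\cB_n$. Since $n$ lies in the closure of the orbit of $n'$, the two elements are $G^\vee$-conjugate. The $Z_{G^\vee}(\tau)$-orbits in the intersection of a $G^\vee$-orbit with the eigenspace are open and closed in that intersection. So $n$ lies in the dense orbit, and $\Pi_v=X(s_v,n,1)$.

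By the first paragraph of the proof of Theorem \ref{thm:local}, we have $e'\in\OO$. Hence $e'$ is $\bfG(K_v)$-conjugate to $e$, and $c_e(\Pi_v)\neq0$. Theorem \ref{thm:local}(i) now gives $r_e(\Frob_v)\sim\bar s_v$.

By Chebotarev's theorem, two homomorphisms $r_e$ obtained in this way are conjugate element by element. As $\bfG$ is simple, $\bar A(\OO)$ is abelian or equal to $S_m$ with $m\le5$. A permutation action of degree at most $5$ is determined by its character. So the two homomorphisms are conjugate.
\end{proof}

\begin{cor}\label{cor:global}
Let $\OO$ be $G_2(a_1)$, $F_4(a_3)$ or $E_8(a_7)$, and let $m=3,4,5$ accordingly. Let $\Pi$ have Satake parameters as in Theorem \ref{thm:global}. There is at most one \'etale $K$-algebra $L$ of degree $m$ along which $\Pi$ has a nonzero Fourier coefficient. If there is one, then for almost all $v$ the Satake parameter of $\Pi_v$ is $\Frob_v(L)\,q_v^{h/2}$, where $\Frob_v(L)\in S_m=R^\vee$.\qed
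\end{cor}

In the situation of the corollary, every partial Langlands $L$-function of $\Pi$ is a product of shifted Artin $L$-functions of the Galois closure of $L$. We make no claim that such a $\Pi$ exists for every $L$.

\section{Unipotent representations of finite reductive groups}

Let $\bfH$ be split over $\Fq$. For an irreducible representation $E$ of its Weyl group, let $\pi_E$ be the corresponding principal series unipotent character, and let $R_E$ be the almost character. Both are trivial when $E$ is trivial. The next lemma is essentially due to Kawanaka and Lusztig. We include the argument because we need the normalization by $r_e$.

\begin{lemma}\label{lem:finite}
Let $\OO\subset\fh$ be special, let $E\in\cF_\OO\otimes\sgn$, and let $e\in\fh(\Fq)$ be nilpotent.
\begin{enumerate}
\item[(a)] If $\langle\gamma_e,\pi_E\rangle\ne0$, then $e$ lies in the closure of $\OO$.
\item[(b)] Let $\OO$ be ordinary and $E=E^\vee_{(y,\sigma)}$. If $e\in\OO$ and $\langle\gamma_e,\pi_E\rangle\ne0$, then $r_e(F)\sim y$. If $\bfH$ is adjoint and simple, the mean of $\langle\gamma_{\bar e_a},\pi_E\rangle$ over the $a$ with $\bar a=y$ is $\dim\sigma$.
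\item[(c)] Suppose that $\OO$ is not ordinary. If $e\in\OO$ and $\langle\gamma_e,\pi_E\rangle\ne0$, then $e$ is not distinguished.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is \cite[Theorem 11.2]{Lus92} together with \cite{AA}.

The multiplicities do not change on passing to the adjoint group, so for (b) and (c) we may assume that $\bfH$ is adjoint and simple. Put $\Gamma=\bar A(\OO)$. For $z\in\Gamma$, let $m(z)$ be the mean of $\langle\gamma_{\bar e_a},\pi_E\rangle$ over the $a$ with $\bar a=z$. Multiplicities are nonnegative. So (b) follows if we show that $m=\dim\sigma\cdot1_y$, where $1_y$ is the characteristic function of the class of $y$.

For $\theta\in\Irr\Gamma$, put
\[
\gamma_\theta=|A(\OO)|^{-1}\sum_{a\in A(\OO)}\theta(\bar a)\,\gamma_{\bar e_a}.
\]
We use two consequences of Lusztig's formula for generalized Gelfand--Graev characters \cite[7.5]{Lus92}. First, $\gamma_\theta$ is a combination of generalized Green functions from the block of $(\OO,\theta)$. In particular it is uniform if $(1,\theta)$ is principal. Second,
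\[
\langle\gamma_e,R_{E'\otimes\sgn}\rangle=\sum_iq^{\,b(\OO)-i}\tr\big(F,\Hom(E',H^{2i}(\cB_e)(i))\big)\qquad(e\in\OO(\Fq)).
\]
By (F1), for $E'\in\cF_\OO$ the right side is $\theta(r_e(F))$ if $E'=E_{(1,\theta)}$, and is zero if $E'$ is not of this form. Therefore, for $(1,\theta)$ principal,
\begin{equation}\label{eq:fourier}
\frac1{|\Gamma|}\sum_{z\in\Gamma}\theta(z)m(z)=\langle\gamma_\theta,\pi_E\rangle=\langle R_{E_{(1,\theta)}\otimes\sgn},\pi_E\rangle .
\end{equation}

Suppose that $\OO$ is ordinary. By \cite[Theorem 4.23]{Lus84}, the right side of (\ref{eq:fourier}) is $\theta(y)\dim\sigma/|Z_\Gamma(y)|$. This proves (b), except for the orbits (\ref{eq:three}). For those it gives $m=\dim\sigma\cdot1_y+k_E\,\sgn$ with a constant $k_E$. Evaluating at an even and at an odd class other than that of $y$, we get $k_E=0$.

This is possible unless $\Gamma=S_3$ and $y$ is odd. In that case $\bfH$ has type $G_2$ and $\gamma_{\sgn}$ is cuspidal. The three characters with labels $(z,1)$, together with the trivial character, add up to a parabolically induced character. Pairing with $\gamma_{\sgn}$ gives $\frac16-\frac12+\frac13+k_E=0$, so again $k_E=0$.

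Suppose that $\OO$ is not ordinary. Then $A(\OO)=\Gamma=S_2$, and the right side of (\ref{eq:fourier}) is $\frac12$ for both $\theta$, again by \cite[Theorem 4.23]{Lus84}. So $m=1_1$. Only one rational class in $\OO$ has $r(F)=1$. By Lemma \ref{lem:levi}, this class meets a split Bala--Carter Levi subalgebra, which is proper. This proves (c).
\end{proof}

\section{Langlands parameters and cell categories}

\subsection{Traces}

Let $\mathcal A$ be a semisimple $\CC$-linear category with a finite set $Y$ of simple objects, and let a group $H$ act on $\mathcal A$. For $g\in H$, put
\[
Q_g(\mathcal A)=\bigoplus_{y\in Y}\Hom(y,gy).
\]
This is the $g$-twisted trace of $\mathcal A$. It is a representation of $Z_H(g)$ of dimension $|Y^g|$, and $Q_1(\mathcal A)$ is the permutation representation $\CC[Y]$. Equivariant endofunctors of $\mathcal A$ act on $Q_g(\mathcal A)$ and commute with $Z_H(g)$.

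Suppose that $\Gamma$ is finite and that $H\times\Gamma$ acts on $\mathcal A$. The characters of equivariant objects give the usual functorial decomposition
\begin{equation}\label{eq:orbifold}
Q_g(\mathcal A^\Gamma)\cong\bigoplus_{y\in\Gamma/\sim}Q_{(g,y)}(\mathcal A)^{Z_\Gamma(y)} .
\end{equation}

\subsection{Cells in the affine Weyl group}

Let $\bc$ be the two-sided cell of the extended affine Weyl group which corresponds to $n$ \cite{Lus89}. Then $a(\bc)=\dim\cB_n$. Let $\mathcal C_\bc$ be its truncated convolution category, and let $\mathcal J_\bc$ be the complexified Grothendieck ring, with basis $(t_w)$. Lusztig's homomorphism turns a $\mathcal J_\bc$-module $M$ into a module $M_v$ over the affine Hecke algebra with parameter $v^2$. We normalize it so that the cell of the identity gives the trivial representation.

We need the following known results.

\begin{theorem}\label{thm:affine}
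\begin{enumerate}
\item[(a)] \cite{Lus87b,Lus89} The simple $\mathcal J_\bc$-modules are indexed as $M(s,\rho)$. The Iwahori-fixed vectors of $X(s,n,\rho)$ form the unique composition factor of $M(s,\rho)_{\sqrt q}$ with $a$-invariant $a(\bc)$. The other factors have smaller $a$-invariant.
\item[(b)] \cite[Theorem 4]{BO} There is a finite centrally extended $R^\vee$-set $Y$ such that $\mathcal C_\bc\cong\Coh_{R^\vee}(Y\times Y)$. In particular, $\mathcal C_\bc$ acts on $\mathcal A=\Coh(Y)$ by $R^\vee$-equivariant functors.
\item[(c)] \cite{BM13}, \cite[Section 8]{BL} One may take for $Y$ the canonical basis in the $K$-theory of $\cB_n$. Thus $Q_s(\mathcal A)\cong\bigoplus_\rho\rho\otimes M(s,\rho)$. At $v=1$ this is $H^*(\cB_n^s)$, as a representation of $Z_{R^\vee}(s)\times W$.
\end{enumerate}
\end{theorem}

The description of $Q_s(\mathcal A)$ in (c) is the localization at $s$ of the equivariant $K$-theory of $\cB_n$; see also \cite{BKK}. Some sources replace $s$ by $s^{-1}$ or $\rho$ by its dual, which does not affect our statements. For $s=1$ and $v=1$ the translations act unipotently. So $W_J$ acts on $Q_1(\mathcal A)\cong H^*(\cB_n)$, up to isomorphism, through its embedding in $W$.

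For $E\in\Irr W_J$, let $E^\spadesuit$ be the corresponding simple module over the asymptotic algebra of $W_J$.

\begin{lemma}\label{lem:a}
Let $E\in\Irr W_J$, $M=M(s,\rho)$ and $X=X(s,n,\rho)$. If $E$ occurs in $M_1$, or $\pi_E$ occurs in $X^{U_J}$, then $a(E)\le a(\bc)$. If $a(E)=a(\bc)$, both multiplicities are equal to the multiplicity of $E^\spadesuit$ in $M$. In that case they vanish unless the cell of $E$ lies in $\bc$.
\end{lemma}
\begin{proof}
The multiplicity $m_E$ of $E_v$ in $M_v$ is the same for generic $v$, for $v=1$ and for $v=\sqrt q$. A Kazhdan--Lusztig element $C_w$ with $a(w)>a(\bc)$ kills $M_v$, whereas some $C_w$ with $a(w)=a(E)$ does not kill $E_v$. This gives the inequality.

For the same reason, the composition factors of $M_{\sqrt q}$ of smaller $a$-invariant contain no $E$ with $a(E)=a(\bc)$. For such $E$, the multiplicity of $\pi_E$ in $X^{U_J}$ is therefore $m_E$.

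Finally let $w\in W_J$, and take the coefficient of $v^{a(\bc)}$ in the identity $\tr(C_w,M_v)=\sum m_E\tr(C_w,E_v)$. We get
\[
\tr(t_w,M)=\sum_{a(E)=a(\bc)}m_E\tr(t_w,E^\spadesuit),
\]
which gives the remaining assertions.
\end{proof}

\subsection{Cells in finite Weyl groups}

Let $\cF=\cF_{\OO_J}\otimes\sgn$, where $\OO_J$ is an ordinary special orbit of $\bfG_J$, and put $\Gamma=\bar A(\OO_J)$. The truncated convolution category $\mathcal C_\cF$ of the corresponding cell is equivalent to $\Coh_\Gamma(S\times S)$. Here $S=\bigsqcup_i\Gamma/\Gamma_i$, where the $\Gamma_i$ are Lusztig's subgroups attached to the left cells. This was conjectured in \cite[3.15]{Lus87a} and proved in \cite{BFO}; see also \cite{LO}. Under this equivalence,
\begin{equation}\label{eq:labels}
(E^\vee_{(y,\sigma)})^\spadesuit=\Hom_{Z_\Gamma(y)}(\sigma,\CC[S^y]).
\end{equation}

To see that the labels in (\ref{eq:labels}) are Lusztig's, note that the two sides have the same multiplicities in all left cell representations \cite[Section 3]{Lus87a}. In the classical types, a member of the family distributes the single entries of a symbol between two rows, and a left cell representation is given by a noncrossing matching of these entries. The member occurs when every arc joins different rows. So two neighbouring entries lie in different rows exactly when they are matched in some cell containing the member, and the multiplicities determine the member. In the exceptional types, the lists of left cell representations show the same, apart from the two representations of dimension $2$ in type $G_2$. These are separated because $E^\vee_{(1,1)}$ is the special representation, characterized by the positivity of the traces of the $t_w$.

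\begin{lemma}\label{lem:biset}
Suppose that the cell of $\cF$ lies in $\bc$. There is a semisimple category $\mathcal Z$, with a finite set $Z$ of simple objects and an action of $R^\vee\times\Gamma$, such that
\begin{equation}\label{eq:biset}
\Hom_{W_J}\big(E^\vee_{(y,\sigma)},Q_s(\mathcal A)\big)\cong\Hom_{Z_\Gamma(y)}\big(\sigma,Q_{(s,y)}(\mathcal Z)\big)
\end{equation}
as representations of $Z_{R^\vee}(s)$, for all semisimple $s$ and all principal pairs $(y,\sigma)$. In particular, if the left side is nonzero, then $(s,y)$ has a fixed point in $Z$.
\end{lemma}
\begin{proof}
The category $\mathcal C_\cF$ is a monoidal subcategory of $\mathcal C_\bc$, whose unit $\mathbf 1_\cF$ is a summand of the unit of $\mathcal C_\bc$. So $\mathcal A'=\mathbf 1_\cF\,\mathcal A$ is a module category over $\mathcal C_\cF$, and $R^\vee$ acts on it by module autoequivalences.

Now $\Coh_\Gamma(S\times S)$ is the category of $\Gamma$-equivariant endofunctors of $\Coh(S)$. By Morita theory \cite[Section 7.12]{EGNO}, the assignment $\mathcal Z\mapsto(\Coh(S)\boxtimes\mathcal Z)^\Gamma$ is a $2$-equivalence from finite semisimple categories with a $\Gamma$-action to finite semisimple $\mathcal C_\cF$-module categories. Let $\mathcal Z$ correspond to $\mathcal A'$. It inherits an action of $R^\vee$ which commutes with $\Gamma$. By (\ref{eq:orbifold}),
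\[
Q_s(\mathcal A')\cong\bigoplus_{y\in\Gamma/\sim}\big(\CC[S^y]\otimes Q_{(s,y)}(\mathcal Z)\big)^{Z_\Gamma(y)} .
\]
The Grothendieck ring of $\mathcal C_\cF$ acts on the first tensor factor, and $Z_{R^\vee}(s)$ acts on the second. The lemma follows from (\ref{eq:labels}) and Lemma \ref{lem:a}.
\end{proof}

The set $Z$ does not depend on $s$. We can therefore identify it by taking $s=1$.

\begin{prop}\label{prop:hyper}
Let $\OO$ be ordinary and $n\in d(\OO)$. For each semisimple $s\in R^\vee$ there is a character $\alpha_s$ of $Z_{R^\vee}(s)$ such that, for all principal pairs $(y,\sigma)$,
\[
\Hom_W\big(E^\vee_{(y,\sigma)},H^*(\cB_n^s)\big)\cong
\begin{cases}\sigma\otimes\alpha_s&\text{if }y=\bar s,\\0&\text{if }y\not\sim\bar s.\end{cases}
\]
\end{prop}
\begin{proof}
Take $J=J_0$ and $\cF=\cF_{d(\OO)}$. By (F1) and Lemma \ref{lem:a}, the cell of $\cF$ lies in $\bc$. For $s=y=1$, formula (\ref{eq:biset}) and (F1) give isomorphisms of $R^\vee$-modules
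\begin{equation}\label{eq:torsor}
\Hom_\Gamma(\sigma,\CC[Z])\cong\sigma\qquad\text{for }(1,\sigma)\text{ principal}.
\end{equation}
The case $\sigma=1$ shows that $\Gamma$ is transitive on $Z$. Counting dimensions, we find $|Z|=|\Gamma|$, or at least $|Z|\ge|\Gamma|-1$ for the orbits (\ref{eq:three}). In either case $Z$ is a $\Gamma$-torsor.

So $R^\vee$ acts on $Z$ through a homomorphism $f:R^\vee\to\Gamma$. By (\ref{eq:torsor}), $f$ and the canonical map give isomorphic pullbacks of every $\sigma$ with $(1,\sigma)$ principal. If $\Gamma$ is abelian, the two maps are equal. If $\Gamma=S_m$, they have the same kernel, and they are conjugate because all automorphisms of $S_m$ are inner for $m\le5$.

We may thus identify $Z$ with $\Gamma$ in such a way that $(s,y)z=yz\bar s^{-1}$. If $y\not\sim\bar s$, there is no fixed point. If $y=\bar s$, the fixed points form a torsor under $Z_\Gamma(y)$, and the stabilizer of $1$ in $Z_{R^\vee}(s)\times Z_\Gamma(y)$ is a copy of $Z_{R^\vee}(s)$. Hence $Q_{(s,y)}(\mathcal Z)$ is induced from a character $\alpha_s$ of this stabilizer. Now apply (\ref{eq:biset}).
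\end{proof}

\begin{rmk}
With $\alpha_s=1$, Proposition \ref{prop:hyper} is the principal series case of \cite[Theorem 2.4]{Lus15}. As the proof there is only indicated, we have not used that theorem. If one grants it, the representation singled out in Theorem \ref{thm:local}(ii) is $X(s,n,1)$.
\end{rmk}

\section{Proof of Propositions \ref{prop:main} and \ref{prop:mean}}\label{s:proof}

We first compare the Frobenius actions on the Springer fibres of $\bfG_J$ and of $\bfG$. We write $\cB^J$ for Springer fibres of $\bfG_J$.

\begin{lemma}\label{lem:base}
Let $\OO_J$ be a special orbit of $\bfG_J$ contained in a special orbit $\OO$ of $\bfG$. Suppose that $\bar x_J=1$ in $\bar A(\OO)$. Then there is a point $e_0\in\OO_J(\Fq)$ with $r^J_{e_0}(F)=1$ and $r_{e_0}(F)=1$.
\end{lemma}

There is nothing to prove if $\bfG_J=\bfG$ or $\bar A(\OO)=1$. We exclude these cases, and with them type $A$.

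\subsection{Classical groups}

Let $V$ be the natural representation. List the Jordan blocks of $e\in\OO(\Fq)$ of good parity in decreasing order. Good parity means even in type $C$, and odd in types $B$ and $D$. After an orthogonal decomposition of $V$, the $j$-th of these blocks has an invariant $\delta_j\in\Fq^\times/\Fq^{\times2}$. It is given by $\langle v,v\rangle$ for a vector $v$ of weight $0$ in the orthogonal case, and by $\langle v,ev\rangle$ for a vector $v$ of weight $-1$ in the symplectic case. By Shoji's normal forms \cite{Sho83}, \cite[Section 2]{Sho07}, $e$ is split if $\delta_{j+1}=-\delta_j$ for all $j$.

Call a set $I$ of blocks in the list a \emph{cut} if it has even cardinality, does not separate blocks of equal size, and is an initial segment (types $C$ and $D$) or a final segment (type $B$). Let $\sigma_I$ be the character of $A(\OO)$ given by the product of the determinants on the multiplicity spaces belonging to $I$. The characters of $\bar A(\OO)$ are generated by the $\sigma_I$ \cite[Section 5]{Som}, \cite[Section 3.4]{Ach}. Comparing $e$ with a split element, we see that $\sigma_I(r_e(F))=1$ exactly when
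\begin{equation}\label{eq:disc}
(-1)^{|I|/2}\prod_{j\in I}\delta_j
\end{equation}
is a square.

Up to isogeny, $\bfG_J$ is a product of general linear groups and of two classical groups. The latter act on the $\pm1$-eigenspaces $V_\pm$ of a lift of $x_J$. Choose $e_0$ to be split in each factor, so that $r^J_{e_0}(F)=1$.

The general linear factors contribute pairs of equal blocks with opposite invariants, and these do not affect (\ref{eq:disc}). Since $\sigma_I(x_J)=1$, a cut $I$ contains an even number of blocks of $V_-$, and hence also of $V_+$. These blocks are consecutive in the lists for $V_\pm$, along which the invariants alternate. So (\ref{eq:disc}) is a square for every $I$, and $r_{e_0}(F)=1$.

\subsection{Exceptional groups}

Suppose first that $x_J$ is trivial in $A(\OO)$. Then $x_J$ lies in a maximal torus of the centralizer of a point of $\OO_J$. The centralizer of this torus is a Levi subgroup of both $\bfG$ and $\bfG_J$. After conjugating in $\bfG_J$, we obtain a split Levi subgroup $\bfL$ of both groups such that $\mathfrak l$ meets $\OO_J$. By Lemma \ref{lem:levi}, a split element of $\mathfrak l(\Fq)$ in $\OO_J$ has the required properties.

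Otherwise $A(\OO)\ne\bar A(\OO)\ne1$. By \cite[Chapter 13]{Lus84} and \cite{Som}, this happens only for $\OO=E_8(b_6)$. In that case $x_J$ has order $3$ in $A(\OO)=S_3$.

Let $e_0$ be split in $\fg_J(\Fq)$. The Frobenius acts on $A(e_0)$ as conjugation by some $a\in S_3$, and $e_0$ is the twist by $a$ of the element $e_1$ in (\ref{eq:b6}). Since $F(x_J)=x_J^q$, we have $\sgn(a)=(\frac q3)$. By (\ref{eq:b6}),
\[
r_{e_0}(F)=\sgn(a)\Big(\frac q3\Big)=1 .
\]
This completes the proof of Lemma \ref{lem:base}.\qed

\subsection{Counting fixed points}

\begin{lemma}\label{lem:count}
Let $\OO_J\subset\OO$ be ordinary special orbits of $\bfG_J$ and $\bfG$. Suppose that $\bfG_J\neq\bfG$ and that $\bar x_J=1$. Let $n\in d(\OO)$, and suppose that the cell of $\cF=\cF_{\OO_J}\otimes\sgn$ lies in $\bc$. Let $Z$ be the set given by Lemma \ref{lem:biset}. For $\bar e\in\OO_J(\Fq)$ and $y=r^J_{\bar e}(F)$, the number of fixed points of $(s,y)$ on $Z$ is
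\[
\sum_{\sigma\in\Irr\bar A(\OO)}\sigma(\bar s)\,\sigma(r_{\bar e}(F)).
\]
\end{lemma}
\begin{proof}
The orbit $\OO$ is not one of (\ref{eq:three}), since for those $\bar x_J=1$ would force $x_J=1$. Also $\bfG_J$ has no factor $G_2$, $F_4$ or $E_8$. So all pairs $(1,\sigma)$ are principal, both for $\OO$ and for $\OO_J$.

\emph{Step 1.} Apply (\ref{eq:biset}) with $s=y=1$. It gives an isomorphism of representations of $R^\vee\times\bar A(\OO_J)$,
\[
\CC[Z]\cong\Hom_{W_J}\big(H^J_{\bar e}\otimes\sgn,\ H^*(\cB_n)\big),
\]
where $H^J_{\bar e}$ is the space of Section \ref{s:galois} for the group $\bfG_J$. The element $y$ acts on $H^J_{\bar e}$ as $F$.

By (F1), any constituent $E$ of $H^*(\cB^J_{\bar e})$ outside $H^J_{\bar e}$ has $a(E\otimes\sgn)>a(\cF)=a(\bc)$. By Lemma \ref{lem:a}, $E\otimes\sgn$ does not occur in $H^*(\cB_n)$. We may therefore replace $H^J_{\bar e}$ by $H^*(\cB^J_{\bar e})$ in the last display.

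\emph{Step 2.} For $E\in\Irr W$ we have
\begin{equation}\label{eq:stalk}
\Hom_{W_J}(E,H^*(\cB^J_{\bar e}))=\Hom_W(E,H^*(\cB_{\bar e}^{x_J})).
\end{equation}
This is the total stalk at $x_J\exp(\bar e)$ of the principal series character sheaf attached to $E$. By \cite[Theorem 10.7]{Lus92}, it vanishes if $E\in\cF_{\OO'}$ with $\dim\OO'<\dim\OO$. By (F1) and (F2), this applies to every constituent of $H^*(\cB_n)\otimes\sgn$ other than the $E_{(1,\sigma)}\in\cF_\OO$. The multiplicity space of $E_{(1,\sigma)}$ is $\sigma$. Hence the number of fixed points is
\begin{equation}\label{eq:sum}
\sum_{\sigma\in\Irr\bar A(\OO)}\sigma(\bar s)\tr(F,N_\sigma),\qquad N_\sigma=\Hom_{W_J}(E_{(1,\sigma)},H^*(\cB^J_{\bar e})).
\end{equation}
By Step 1, $F$ acts on $N_\sigma$ through $r^J_{\bar e}(F)$.

\emph{Step 3.} Apply Proposition \ref{prop:hyper} with the simply connected cover of $\bfG$ in the role of $G^\vee$, with $\bar e$ in the role of $n$, and with a lift of $x_J$ in the role of $s$. Let $A_J$ be the component group of the centralizer of $\bar e$ in $\bfG_J$. Since $\bar x_J=1$, the proposition and (\ref{eq:stalk}) show that $N_\sigma\cong\sigma\otimes\alpha$ as representations of $A_J$, for a character $\alpha$ which does not depend on $\sigma$.

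By (F3), truncated induction takes the special member of $\cF_{\OO_J}\otimes\sgn$ to $E_{(1,1)}\otimes\sgn$. Both orbits are ordinary, so tensoring with $\sgn$ preserves special representations. It follows that the restriction of $E_{(1,1)}$ to $W_J$ contains the Springer representation of $\OO_J$ for the trivial local system. So $N_1$ contains the trivial representation of $A_J$, and $\alpha=1$.

\emph{Step 4.} Let $e_0$ be as in Lemma \ref{lem:base}, and write $\bar e$ as the twist of $e_0$ by $a\in A_J$. Then $r_{\bar e}(F)$ is the image of $a$ in $\bar A(\OO)$, and $F$ acts on $N_\sigma$ as $a$. By Step 3, $\tr(F,N_\sigma)=\sigma(r_{\bar e}(F))$. Substituting this in (\ref{eq:sum}) proves the lemma.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Every constituent of $X^{U_J}$ has the form $\pi_E$ with $E\in\Irr W_J$. Choose one with $\langle\gamma_{\bar e},\pi_E\rangle\ne0$. Let $\OO_J$ be the special orbit of $\bfG_J$ such that $E\in\cF_{\OO_J}\otimes\sgn$, and let $\OO'$ be the $\bfG$-orbit containing it.

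By Lemma \ref{lem:finite}(a), $\bar e$ lies in the closure of $\OO_J$, so $\OO'\ge\OO$. By Lemma \ref{lem:a} and (F3),
\[
\dim\cB_n\ \ge\ a(E)\ =\ b(d_S(\OO',x_J))\ \ge\ b(d(\OO'))\ \ge\ b(d(\OO)).
\]
This proves the first assertion of (a).

Suppose that $n\in d(\OO)$. Then equality holds throughout, so $d_S(\OO',x_J)=d(\OO')=d(\OO)$. Therefore $\OO'\le d(d(\OO'))=\OO$. We conclude that $\OO'=\OO$, that $\bar e\in\OO$, and, by (F3), that $\bar x_J=1$. This proves (a). The $\bfG_J$-orbits in $\OO\cap\fg_J$ are open and closed in it, so we also have $\bar e\in\OO_J$.

Now assume the hypotheses of (b). Since $\bar e$ is distinguished, Lemma \ref{lem:finite}(c) shows that $\OO_J$ is ordinary. By Lemma \ref{lem:finite}(b), $E=E^\vee_{(y,\sigma)}$ with $y=r^J_{\bar e}(F)$. Since $a(E)=a(\bc)$, Lemma \ref{lem:a} shows that the cell of $E$ lies in $\bc$ and that $E$ occurs in $Q_s(\mathcal A)$.

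If $\bfG_J=\bfG$, we may assume that $J=J_0$, because $\bfG$ is adjoint. Then $y\sim\bar s$ by Proposition \ref{prop:hyper}.

If $\bfG_J\ne\bfG$, then $(s,y)$ has a fixed point in $Z$ by Lemma \ref{lem:biset}. So the sum in Lemma \ref{lem:count} is nonzero. By the orthogonality of the characters of $\bar A(\OO)$, we get $r_{\bar e}(F)\sim\bar s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Let $\alpha_s$ be as in Proposition \ref{prop:hyper}. It occurs in $H^*(\cB_n^s)$ because $(\bar s,1)$ is principal.

The preceding proof shows that a constituent $\pi_E$ of $X(s,n,\rho)^{U_{J_0}}$ can meet $\gamma_{\bar e_a}$ only if $E\in\cF_\OO\otimes\sgn$. By Lemma \ref{lem:a} and Proposition \ref{prop:hyper}, the members of this family which occur are among the $E^\vee_{(\bar s,\sigma)}$, with multiplicities $\dim\Hom_{Z_{R^\vee}(s)}(\rho,\sigma\otimes\alpha_s)$. By Lemma \ref{lem:finite}(b), each copy contributes $\dim\sigma$ to the mean.
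\end{proof}

\end{document}
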